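\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\preccurlyeq}

\begin{document}

\title[Eguchi-Hanson metrics and bounded scalar curvature]{Heat flow on the moduli space of Eguchi-Hanson metrics and Ricci flow singularities with bounded scalar curvature}
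\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If an Eguchi-Hanson metric depends slowly on time and on $n-4$ further variables, then the Ricci flow reduces to the linear heat equation for a map into the moduli space $\R^3\setminus\{0\}$. We lift to a true Ricci flow a polynomial solution which reaches the missing origin. It follows that every closed manifold of dimension $n\geq5$ carries a Ricci flow which becomes singular in finite time while its scalar curvature stays bounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Ricci flow $\partial_tg=-2\Ric(g)$ on a closed manifold can be continued as long as its curvature tensor is bounded (cf. \cite{Ham}), and \v Se\v sum \cite{Ses} showed that a bound on the Ricci tensor is enough. It has long been conjectured that a bound on the scalar curvature is enough as well. This is true in dimensions at most three by the Hamilton-Ivey pinching estimate (cf. \cite{Ham}), for K\"ahler metrics \cite{Zha}, for singularities of type I \cite{EMT}, and in dimensions below eight under an extra hypothesis on the injectivity radius \cite{BD}. The possible singularities were analysed by Bamler and Zhang \cite{BZ}, Simon \cite{Sim} and Bamler \cite{Bam}. Two preprints of September 2026 prove the conjecture in dimension four \cite{O4} and disprove it in sufficiently high dimension \cite{Ohigh}. In this paper we disprove it in every dimension $n\geq5$ and on every closed manifold. The setting is as follows.

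On one side we have the Eguchi-Hanson metrics on $X=T^*S^2$. They are Ricci-flat and are parametrised by a vector $\zeta\in\R^3\setminus\{0\}$, and their maximal curvature is a multiple of $|\zeta|^{-1}$. The $L^2$-metric on this moduli space is Euclidean, so the harmonic map flow for $\zeta(x,t)$, $x\in\R^{n-4}$, is
\begin{equation}\label{eq:heat}
H\zeta:=\partial_t\zeta-\Delta_x\zeta=0.
\end{equation}
On the other side we have the Ricci flow on $X\times\R^{n-4}$. Its adiabatic limit, in which the fibres are small compared with the scale on which they vary, is \eqref{eq:heat}. A vector valued solution of \eqref{eq:heat} can avoid the origin for $t<0$ and vanish to a high order $m$ at $(x,t)=(0,0)$. The adiabatic approximation then improves as the singular time approaches. The curvature blows up at a rate which grows with $m$, but the Ricci tensor stays so small and so concentrated that it does not make the scalar curvature unbounded. We prove the following theorem.

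\begin{theorem}\label{thm:main}
Let $n\geq5$. There is an integer $N_0$ such that for every closed $n$-manifold $M$ and every integer $N\geq N_0$ there are a smooth Ricci flow $g(t)$ on $M$, $0\leq t<T<\infty$, and a constant $C$ with
\begin{equation*}
\sup_{M\times[0,T)}|\Scal|\leq C,\qquad
\frac{1}{C(T-t)^{N}}\leq\max_M|\Rm(g(t))|\leq\frac{C}{(T-t)^{N}}.
\end{equation*}
For suitable base points the rescaled metrics $(T-t)^{-N}g(t)$ converge, in the pointed $C^2$ sense, to the product of an Eguchi-Hanson metric and $\R^{n-4}$.
\end{theorem}

\textbf{The results of OpenAI.} The counterexamples of \cite{Ohigh} live in sufficiently high dimension, and in one fixed high dimension they have power law blow-up with arbitrarily large exponents. As far as we know, the dimensions between four and that range were open. Theorem \ref{thm:main} covers all of them and places no condition on the manifold. Together with \cite{O4} it shows that bounded scalar curvature prevents finite time singularities exactly in the dimensions $n\leq4$. Our proof uses neither preprint.

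\textbf{The adiabatic limit.} The method comes from Janner \cite{Jan}, who, extending work of Hong \cite{Hong}, lifts perturbed geodesics on the moduli space of flat connections over $\Sigma$ to Yang-Mills connections on $\Sigma\times S^1$ when $\Sigma$ is small. One splits a perturbation into its part tangent to the moduli space and the rest, proves linear estimates with different weights for the two parts, and absorbs the quadratic terms. We follow this plan for a parabolic equation, with a noncompact fibre and an adiabatic parameter that tends to zero at one point of space-time.

Several other ideas are borrowed. Eguchi-Hanson metrics were glued into Einstein metrics by Biquard \cite{Biq}, in families by Joyce and Karigiannis \cite{JK}, and into four-dimensional ancient or immortal Ricci flows by Brendle and Kapouleas \cite{BK} and by Deruelle and Ozuch \cite{DO}. Lemma \ref{lem:model} adapts the Liouville argument of \cite{BK}. Our parametrix is patched together as in Sz\'ekelyhidi \cite{Sze}, and the coupling of an inner and an outer problem is in the spirit of \cite{DPW}. Singularities modelled on a high mode of a linear equation go back to Vel\'azquez \cite{Vel}, and Stolarski \cite{Sto} showed that they can have bounded mean curvature.

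\textbf{Outline.} Section \ref{sec:pre} fixes the gauge. In sections \ref{sec:mod} and \ref{sec:heat} we describe the moduli space and choose a solution of \eqref{eq:heat}. Section \ref{sec:norms} introduces the norms and section \ref{sec:approx} the approximate flows. The linear estimates are in section \ref{sec:lin}, and the quadratic estimates and the improved bound for the tangential part are in section \ref{sec:quad}. We construct the flow in section \ref{sec:fix}, bound its scalar curvature in section \ref{sec:scal} and prove theorem \ref{thm:main} in section \ref{sec:main}. The appendix treats the two model equations.

\begin{remark}
For $n=4$ there is no variable $x$, and \eqref{eq:heat} has only constant solutions. For $n\geq5$ it matters that $\zeta$ is a vector, since a positive solution of the heat equation cannot reach zero. We make no attempt to minimise $N_0$.
\end{remark}

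\section{Preliminaries}\label{sec:pre}

We write $\Delta=\operatorname{div}\nabla$, and $L=\nabla^*\nabla+\dots$ denotes the Lichnerowicz Laplacian on symmetric $2$-tensors. The spaces $C^{j,\alpha}$ are parabolic H\"older spaces, in which a time derivative counts twice, and $\alpha=\frac18$ throughout. We use the standard parabolic Schauder and $L^p$ estimates (cf. \cite{LSU}). We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Given a time dependent reference metric $G$ and a vector field $\cT$ on space-time with $dt(\cT)=1$, the Ricci-DeTurck operator is
\begin{equation*}
\Phi(g)=\Lie_\cT g+2\Ric(g)-\Lie_Wg,\qquad W^k=g^{ij}\big(\Gamma(g)^k_{ij}-\Gamma(G)^k_{ij}\big).
\end{equation*}
It is strictly parabolic with scalar principal part, and
\begin{equation}\label{eq:expand}
\Phi(G+h)=\Lie_\cT G+2\Ric(G)+\Lie_\cT h+L_Gh+Q(h).
\end{equation}
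Here $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients that are smooth functions of $h$.

\begin{lemma}\label{lem:gauge}
Let $M$ be closed. Assume that $g$ and $G$ are locally $C^{2,\alpha}$ and $\cT$ is locally $C^{1,\alpha}$ on $M\times[t_0,t_1)$, and that $\Phi(g)=0$. Then there is a smooth Ricci flow on $M\times(t_0,t_1)$ which is isometric to $g(t)$ at each time. For $t>t_0$ the function $\Scal(g)$ is $C^{2,\alpha}$ and
\begin{equation}\label{eq:scal}
(\cT-W-\Delta_g)\Scal(g)=2|\Ric(g)|^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_tg=-2\Ric(g)+\Lie_Yg$ with $Y=W+\partial_t-\cT\in C^{1,\alpha}$. Fix a smooth metric $\bar g$ and solve the harmonic map flow with drift $\partial_t\varphi=\Delta_{g,\bar g}\varphi+d\varphi(Y)$, starting from the identity at a time $t'$. For a short time, uniform for $t'$ in compact intervals, $\varphi$ is a family of diffeomorphisms of class $C^{3,\alpha}$. Then $\varphi_*g$ is a $C^{2,\alpha}$ solution of the Ricci-DeTurck flow with reference metric $\bar g$. It is therefore smooth for $t>t'$ and isometric to a smooth Ricci flow. These flows fit together, because isometries between smooth metrics are smooth and the Ricci flow is unique. Pulling back the evolution equation of the scalar curvature gives \eqref{eq:scal}.
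\end{proof}

\section{The moduli space of Eguchi-Hanson metrics}\label{sec:mod}

We identify the complement of the zero section in $X=T^*S^2$ with $(\mathbb H\setminus\{0\})/\pm1$. We denote its points by $p$ and set
$$r=|p|,\qquad w=(1+r^4)^{1/4}.$$
Let $E_1,E_2,E_3$ be the vector fields $p\qi,p\qj,p\qk$ and let $\sigma_1,\sigma_2,\sigma_3$ be the dual forms on the spheres, so that $d\sigma_1=-2\sigma_2\wedge\sigma_3$ and cyclically. The Eguchi-Hanson metric $g_1$ has the orthonormal coframe
$$\theta^0=w^{-1}r\,dr,\quad\theta^1=w^{-1}r^2\sigma_1,\quad\theta^2=w\sigma_2,\quad\theta^3=w\sigma_3.$$
It is complete and hyperk\"ahler, $g_1-|dp|^2=O(r^{-4})$ and $|\Rm|=O(w^{-6})$. All such decay estimates are understood with derivatives. On radial functions $\Delta=r^{-3}\partial_r(rw^2\partial_r)$, which gives
\begin{equation}\label{eq:barrier}
-\Delta w^{-\beta}=\beta w^{-\beta-2}\big(4-(\beta+2)r^4w^{-4}\big)\geq\beta(2-\beta)w^{-\beta-2},\qquad0<\beta<2.
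\end{equation}

For $\nu=\nu_0+\nu_1\qi+\nu_2\qj+\nu_3\qk$ we define
$$V(\nu)=\nu_0r\partial_r+\nu_1E_1+r^2w^{-2}(\nu_2E_2+\nu_3E_3),\qquad\kappa(\nu)=2\nu_0g_1-\Lie_{V(\nu)}g_1.$$
The field $V(\nu)$ is smooth on $X$, since $r^2$ is the norm in the fibres of $T^*S^2$ and $r^2E_2$, $r^2E_3$ are multiples of the two tautological horizontal fields. Moreover $V(\nu)=p\nu+O(|\nu|r^{-3})$. A direct computation gives $\kappa(\qi)=0$ and
\begin{gather*}
\kappa(1)=2w^{-4}(\theta^2\theta^2+\theta^3\theta^3-\theta^0\theta^0-\theta^1\theta^1),\\
\kappa(\qj)=-4w^{-4}(\theta^0\theta^2+\theta^1\theta^3),\qquad\kappa(\qk)=-4w^{-4}(\theta^0\theta^3-\theta^1\theta^2).
\end{gather*}
These three tensors are pointwise orthogonal and have length $4w^{-4}$. We denote their span by $\mathcal K$. The next lemma is well known (cf. \cite{Biq,BK}).

\begin{lemma}\label{lem:kernel}
The elements of $\mathcal K$ are trace free and divergence free. Let $\beta>0$. The solutions of $Lu=0$ with $u=O(w^{-\beta})$ are the elements of $\mathcal K$. If $u=O(w^{-2-\beta})$, then $\int_X\langle Lu,u\rangle\geq0$, with equality only for $u\in\mathcal K$.
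\end{lemma}

\begin{proof}
On the trace, $L$ is the scalar Laplacian. A trace free tensor can be written as $\sum_a\omega_a\circ\eta_a$, where the $\omega_a$ are the parallel K\"ahler forms and the $\eta_a$ are $2$-forms of the opposite duality. Then $L$ acts as the Hodge Laplacian on each $\eta_a$, which proves the inequality. The tensors above are constant multiples of $\omega_a\circ d(w^{-2}\sigma_1)$, so they are divergence free and lie in the kernel. Conversely let $\eta$ be a decaying harmonic $2$-form. Then $d\eta$ and $d^*\eta$ vanish by the Bochner formula and the maximum principle. The leading term of $\eta$ is $r^{-2}$ times a constant form, and it vanishes because $\eta$ is closed. Hence $\eta\in L^2$, and the space of $L^2$ harmonic $2$-forms on $X$ is one-dimensional (cf. \cite{HHM}).
\end{proof}

To a quaternion $q\neq0$ we associate the metric $g_q=|q|^2g_1$, the asymptotic coordinate $y=pq$ and the modulus
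$$\zeta=\bar q\,\qi\,q\in\operatorname{Im}\mathbb H=\R^3,\qquad|\zeta|=|q|^2.$$
If $q$ depends on parameters, we put $\nu_a=(\partial_aq)q^{-1}$ and $D_a=\partial_a-V(\nu_a)$. We also write $D_a$ for the Lie derivative of tensors on the fibres $X$. Since $\partial_a\zeta=\bar q(\bar\nu_a\qi+\qi\nu_a)q$, there is a linear isomorphism $k_q:\R^3\to\mathcal K$ with
\begin{equation}\label{eq:k}
D_ag_q=|q|^2\kappa(\nu_a)=k_q(\partial_a\zeta),\qquad|k_q(v)|_{g_q}=\frac{2|v|}{|q|^2w^4}.
\end{equation}
In particular $\langle k_q(v),k_q(v')\rangle_{L^2(g_q)}=c_0\langle v,v'\rangle$ with a universal constant $c_0$. The curvature of this connection is the vertical field
\begin{equation}\label{eq:Omega}
\Omega_{ab}=[D_a,D_b]=[V(\nu_a),V(\nu_b)]-V([\nu_a,\nu_b]),\qquad|\Omega_{ab}|_{g_1}\leq C|\nu_a||\nu_b|w^{-3}.
\end{equation}

\begin{lemma}\label{lem:geod}
The $L^2$-projection of $D_aD_ag_q-D_ag_q\circ D_ag_q$ to $\mathcal K$ is $k_q(\partial_a^2\zeta)$.
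\end{lemma}

\begin{proof}
Write $g=g_q$ and $\Gamma_{ab}=D_aD_bg-\frac12(D_ag\circ D_bg+D_bg\circ D_ag)$. Since $D_ag$ is trace free, $D_a$ preserves the volume form of the fibres. Differentiating under the integral, which the decay allows, we get
$$c_0\,\partial_a\langle\partial_b\zeta,\partial_c\zeta\rangle=\langle\Gamma_{ab},D_cg\rangle_{L^2}+\langle D_bg,\Gamma_{ac}\rangle_{L^2}.$$
Moreover $\Gamma_{ab}-\Gamma_{ba}=\Lie_{\Omega_{ab}}g$ is orthogonal to $\mathcal K$. The Koszul formula yields $\langle\Gamma_{ab},D_cg\rangle_{L^2}=c_0\langle\partial_a\partial_b\zeta,\partial_c\zeta\rangle$. By adding a parameter we can make $\partial_c\zeta$ arbitrary.
\end{proof}

\section{Heat flow on the moduli space}\label{sec:heat}

Let $x\in\R^{n-4}$, $t\leq0$ and $\rho=(|x|^4+t^2)^{1/4}$. For even $j$ let $P_j=\exp(t\Delta_x)|x|^j$. This is a caloric polynomial, parabolically homogeneous of degree $j$. For $t<0$ it is a nonzero multiple of $|t|^{j/2}$ times the Laguerre polynomial of degree $j/2$ and parameter $\frac{n-6}2>-1$, evaluated at $|x|^2/4|t|$. Consecutive Laguerre polynomials have no common zero, and $P_j(x,0)=|x|^j$. Hence $P_j$ and $P_{j+2}$ have no common zero in $\{t\leq0,\ \rho>0\}$.

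We set $m=2N-2$ and choose the solution
$$\zeta^0=P_m\,\qi+P_{m+2}\,\qj$$
of \eqref{eq:heat}. By homogeneity, $c\rho^{m+2}\leq|\zeta^0|\leq C\rho^m$ for $\rho\leq1$. As $\{t\leq0,\ \rho>0\}$ is contractible, $\zeta^0=|\zeta^0|(\qi\cos\phi+\qj\sin\phi)$ for a smooth function $\phi$. Then $q^0=|\zeta^0|^{1/2}\exp(-\qk\phi/2)$ has modulus $\zeta^0$. We define the scales
$$\lambda=|q^0|,\qquad\eps=\rho^{m/2},\qquad\ell=\rho^3.$$
For $\rho\leq1$ and every derivative $\partial^{(j)}$ of parabolic order $j$ we have
\begin{equation}\label{eq:slow}
c\rho\eps\leq\lambda\leq C\eps,\qquad|\partial^{(j)}q^0|\leq C_j\lambda\ell^{-j}.
\end{equation}
Thus $\lambda$ is the size of the fibre and $\ell$ is a lower bound for the scale on which it varies.

We work in the region $\rho<16a$, where $a$ is small. The notation $A\lesssim B$ means $A\leq CB$, with $C$ depending only on $n$ and $m$. The notation $A\pl B$ means $A\lesssim\rho^{-c}B$, \emph{with $c$ independent of $m$}. For example $\lambda\pl\eps$, $\eps\pl\lambda$ and $\ell^{-1}\pl1$. Only finitely many exponents $c$ will occur. We fix $m$ so large that, in each case,
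\begin{equation}\label{eq:gain}
A\pl\eps^{1/8}B\quad\text{implies}\quad A\lesssim\rho B\lesssim aB.
\end{equation}
This determines $N_0$. Afterwards we choose $a$ small, and finally a short time $T$.

\section{Norms}\label{sec:norms}

On $X\times\R^{n-4}\times(-\infty,0)$ we use $y=pq^0$, so that $|y|=\lambda r$, and the functions
$$s=\lambda w=(\lambda^4+|y|^4)^{1/4},\qquad\varsigma=(|x|^4+|y|^4)^{1/4},\qquad R=(\rho^4+|y|^4)^{1/4}.$$
All tensors are defined on $\mathcal N=\{\rho<16a,\ |y|<16a\}$.

Near a point with $s\leq2\ell$ over the base point $b=(x,t)$ we measure tensors with the \emph{frozen metric} $\lambda(b)^2g_1+|dx|^2$, in the coordinates $(p,x,t)$. Near a point with $s\geq\ell$ we use the flat metric $|dy|^2+|dx|^2$, in the coordinates $(y,x,t)$. We denote by $[h]_j$ the $C^{j,\alpha}$-norm of $h$ on a parabolic ball of radius $cs$ around the point, intersected with $\mathcal N$, where a derivative of order $i$ is multiplied by $s^i$. By \eqref{eq:slow} the two definitions are uniformly equivalent where both apply. The Banach spaces $\cX$ and $\cY$ of symmetric $2$-tensors have the norms
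$$\|h\|_\cX=\sup R^{-m}s^{1/2}[h]_2,\qquad\|f\|_\cY=\sup R^{-m}s^{5/2}[f]_0.$$
If $\|h\|_\cX\leq1$, then $[h]_2\pl\eps^{3/2}$ for $|y|\leq\rho$ and $[h]_2\lesssim R^{m-1/2}$ for $|y|\geq\rho$. Hence
\begin{equation}\label{eq:hsmall}
[h]_2\lesssim a\|h\|_\cX.
\end{equation}

For a function $\xi(x,t)$ we define $|\xi|_j$ in the same way, with $\rho$ in place of $s$. We fix a number $\tau\notin\mathbb Z$ between $9m/8$ and $9m/8+1$, so that $\rho^\tau\leq\eps^{9/4}\pl\rho^\tau$.

\begin{definition}
$\mathfrak X$ is the set of maps $\xi:\{\rho<16a,\ t<0\}\to\R^3$ with
$$|\xi|_2\leq\rho^\tau,\qquad|\xi|_3\leq\rho^\tau\eps^{-1}.$$
\end{definition}

We say that a sequence converges \emph{weakly} if it is bounded in the relevant norm and converges locally uniformly. By interpolation it then converges locally in every H\"older norm of lower order.

\section{Approximate Ricci flows}\label{sec:approx}

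For a map $q(x,t)$ let $G[q]$ be the metric on $X\times\R^{n-4}$ which restricts to $g_q$ on the fibres and for which $D_1,\dots,D_{n-4}$ are orthonormal and orthogonal to the fibres. If we replaced $g_1$ by $|dp|^2$ and $V(\nu)$ by $p\nu$, then $G[q]$ would be $|d(pq)|^2+|dx|^2$, and $D_t$ would be the time derivative at fixed $pq$.

Let $\xi\in\mathfrak X$. There is a unique small $z$ in the span of $1,\qj,\qk$ such that $q=e^zq^0$ has modulus $\zeta^0+\xi$. It is a smooth function of $(\bar q^0)^{-1}\xi(q^0)^{-1}$, and so
\begin{equation}\label{eq:z}
|z|_2\pl\eps^{1/4},\qquad|z|_3\pl\eps^{-3/4}.
\end{equation}
In particular $q$ satisfies the derivative bounds in \eqref{eq:slow} up to order $2+\alpha$. Let $\Psi$ be the diffeomorphism which acts on each fibre by the time one flow of $V(z)$. It sends $p$ to $pe^z+O(|z|r^{-3})$ and multiplies $r$ by $|e^z|$. With $\chi_\ell=\chi(|y|/\ell)$ we define
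\begin{gather*}
G_\xi=\chi_\ell\Psi_*G[q]+(1-\chi_\ell)(|dy|^2+|dx|^2),\qquad
\cT_\xi=\chi_\ell\Psi_*D_t+(1-\chi_\ell)\partial_t|_y,\\
K_\xi(v)=\chi(2|y|/\ell)\,\Psi_*k_q(v),\qquad
c_0\langle\pi_\xi h,v\rangle=\int_{\text{fibre}}\langle h,K_\xi(v)\rangle .
\end{gather*}
Here $v\in\R^3$, the tensor $K_\xi(v)$ vanishes on horizontal vectors, and the integral is taken with $G_\xi$. The function $\pi_\xi h$ of $(x,t)$ is the part of $h$ tangent to the moduli space. We let $\Phi_\xi$ be the operator $\Phi$ with the data $G_\xi,\cT_\xi$, and
\begin{equation*}
\cD_\xi h=\Lie_{\cT_\xi}h+L_{G_\xi}h+K_\xi(\lambda^{-2}\pi_\xi h).
\end{equation*}
By \eqref{eq:k}, the $C^{0,\alpha}$-norm of $\pi_\xi h$ at the scale $\lambda$ is $\lesssim\rho^m\lambda^{3/2}\|h\|_\cX$. Therefore
\begin{equation}\label{eq:mass}
[K_\xi(\lambda^{-2}\pi_\xi h)]_0\lesssim\rho^m\lambda^{-5/2}w^{-4+\alpha}\|h\|_\cX,
\end{equation}
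and $\cD_\xi:\cX\to\cY$ is bounded.

Two comparisons follow from \eqref{eq:slow}. They refer to $[\,\cdot\,]_2$ for metrics and to $s[\,\cdot\,]_1$ for vector fields.
\begin{itemize}
\item[(A)] Let $\mu\leq c\ell$. Over a parabolic ball of radius $\mu$ in the base and for $s\leq\mu$, the pair $(G_0,\cT_0)$ differs by $O(\mu/\ell)$ from the frozen metric and $\partial_t|_p$.
\item[(B)] For $r\geq1$ it differs by $O(w^{-4})$ from the flat metric and $\partial_t|_y$. The difference vanishes for $|y|\geq2\ell$.
\end{itemize}

\begin{lemma}\label{lem:approx}
For $\xi\in\mathfrak X$ the following holds.
\begin{enumerate}
\item $[G_\xi-G_0]_2+s[\cT_\xi-\cT_0]_1\lesssim a$ and $\|\cD_\xi-\cD_0\|_{\cX\to\cY}\lesssim a$.
\item $\Phi_\xi(G_\xi)=K_\xi(H\xi)+E_\xi$, where $\|E_\xi\|_\cY\lesssim a$ and $|\pi_\xi E_\xi|\pl\eps^4$.
\item $|\Ric(G_\xi)|\lesssim R^ms^{-5/2}$.
\end{enumerate}
\end{lemma}

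\begin{proof}
(1) The fibre metrics of $\Psi_*G[q]$ and $G[q^0]$ differ by $O(|z|w^{-4})$. The horizontal lifts of $\partial_a$ would agree if $V(\nu)$ were $p\nu$. Hence they differ by a vertical field of length $O\big(sw^{-4}(|\partial_az|+|z||\nu_a^0|)\big)$. These differences depend smoothly on $p,z,\partial_az$ and $\nu_a^0$. By \eqref{eq:z},
\begin{equation}\label{eq:diff}
[G_\xi-G_0]_2+s[\cT_\xi-\cT_0]_1\pl w^{-4}\big(\eps^{1/4}+s^3\eps^{-3/4}\big)\pl\eps^{1/4}
\end{equation}
for $|y|\leq2\ell$, and the left side is zero elsewhere. The operators $K_\xi$ and $\pi_\xi$ change by a relative amount $\pl\eps^{1/4}$ as well. Now use \eqref{eq:gain}.

(2), (3) For $|y|\geq2\ell$ everything vanishes. For $\ell\leq|y|\leq2\ell$ we have $w^{-4}\pl\eps^4$. Thus (B) and \eqref{eq:diff} bound $[\Phi_\xi(G_\xi)]_0$ and $|\Ric(G_\xi)|$ by $\pl\eps^{13/4}$, whereas the weight $R^ms^{-5/2}$ is at least $\eps^2$.

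For $|y|\leq\ell$ we compute with $G=G[q]$ and $g=g_q$. The projection to $\R^{n-4}$ is a Riemannian submersion with Ricci-flat minimal fibres over a flat base. The formulas of O'Neill (cf. \cite[9.36]{Bes}) give
\begin{align*}
2\Ric|_{\text{fibre}}&=-\textstyle\sum_i(D_iD_ig-D_ig\circ D_ig)+O(|\Omega|^2),\\
2\Ric(D_i,\cdot)|_{\text{fibre}}&=\operatorname{div}_g(D_ig)+O(|D\Omega|+|\Omega||Dg|),\\
2\Ric(D_i,D_j)&=-\tfrac12\langle D_ig,D_jg\rangle+O(|\Omega|^2).
\end{align*}
The tensor $\Lie_{D_t}G$ has vertical part $D_tg$, mixed part dual to $\pm\Omega_{ti}$, and no horizontal part. The only term of size $\ell^{-1}s^{-1}$ would be $\operatorname{div}_g(D_ig)$, and it vanishes by lemma \ref{lem:kernel}. The other terms involve derivatives of $q$ of parabolic order at most two. By \eqref{eq:k} and \eqref{eq:Omega} they are $\lesssim\ell^{-2}w^{-4}$ in $[\,\cdot\,]_0$, and so is $K_\xi(H\xi)$. The weight satisfies $R^ms^{-5/2}\gtrsim\eps^{-1/2}w^{-5/2}$. This proves (3) and the first bound in (2).

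By lemma \ref{lem:geod} and $H\zeta^0=0$, the tensor
$$D_tg-\textstyle\sum_i(D_iD_ig-D_ig\circ D_ig)-k_q(H\xi)$$
is orthogonal to $\mathcal K$ on the whole fibre. Thus only the terms $O(|\Omega|^2)$ and the cut-off contribute to $\pi_\xi E_\xi$. They contribute $\lesssim\lambda^4\ell^{-4}$ and $\lesssim\lambda^6\ell^{-6}$, respectively.
\end{proof}

\section{Parabolic estimates}\label{sec:lin}

We need a right inverse of $\cD_0$. No initial or boundary values are prescribed, and this freedom is what allows the solution to vanish to high order at $R=0$.

\begin{theorem}\label{thm:linear}
For $a$ small there is a weakly continuous linear operator $\cP:\cY\to\cX$ with $\|\cP\|\lesssim1$ and $\cD_0\cP f=f$ on $\{R\leq6a\}$.
\end{theorem}

\begin{proof}
We use the intermediate scales $\mu_1=\rho^{m/3}$, $\mu_2=\rho^{m/4}$ and $\mu_3=\rho^{m/5}$. For $m$ large,
$$\lambda\ll\mu_1\ll\mu_2\ll\mu_3\ll\ell,$$
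and each ratio of consecutive scales is $\lesssim\rho^2$. Let $\|f\|_\cY\leq1$. We split $\chi(R/6a)f=f_1+f_2$, where $f_2=\chi(s/\mu_2)\chi(R/6a)f$.

\medskip
\textbf{Step 1.} There is $h_1$ with $\|h_1\|_\cX\lesssim1$ and $\|\cD_0h_1-f_1\|_\cY\lesssim a$.

\begin{proof}[Proof of step 1]
We regard $f_1$ as a tensor in the flat coordinates $(y,x,t)$. Lemma \ref{lem:flat}, applied to each component, gives a solution $u$ of the flat heat equation with right side $f_1$ and $|u|\lesssim R^m|y|^{-1/2}$. It is invariant under $y\mapsto-y$. The Schauder estimates give the corresponding bound on two derivatives. Put $h_1=(1-\chi(s/\mu_1))u$.

Around each point of $\{y=0\}$ the function $u$ is caloric on a parabolic ball of radius $c\mu_2$, and its mean modulus there is $\lesssim\rho^m\mu_2^{-1/2}$. Hence $[u]_2\lesssim\rho^m\mu_2^{-1/2}$ where $\mu_1\leq s\leq2\mu_1$. Relative to the weight of $\cY$, the commutator with the cut-off is therefore $\lesssim(\mu_1/\mu_2)^{1/2}$. By (B), passing from the flat operator to $\Lie_{\cT_0}+L_{G_0}$ costs $(\lambda/\mu_1)^4$. Finally $h_1$ vanishes for $s\leq\mu_1$, so its projection $\pi_0h_1$ gains a factor $(\lambda/\mu_1)^{1/2}$ in \eqref{eq:mass}.
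\end{proof}

\textbf{Step 2.} There is $h_2$ with $\|h_2\|_\cX\lesssim1$ and $\|\cD_0h_2-f_2\|_\cY\lesssim a$.

\begin{proof}[Proof of step 2]
Choose a partition of unity $\varphi_b$ on the base, subordinate to parabolic balls of radius $\mu_3(b)$ whose doubles have bounded overlap. Choose cut-offs $\psi_b$ supported in the doubled balls and equal to $1$ on the support of $\varphi_b$. Let $u_b$ be the solution given by lemma \ref{lem:model}, rescaled to the frozen metric at $b$, of
$$(\partial_t+L+\lambda(b)^{-2}\Pi)u_b=\varphi_bf_2.$$
Since $f_2$ is supported in $s\leq2\mu_2$, we can apply the lemma with both $\beta=\frac12$ and $\beta=\frac32$. This gives
$$[u_b]_2\lesssim\rho^ms^{-1/2}\min(1,\mu_2/s).$$
Put $h_2=\sum_b\psi_b\,\chi(s/\mu_3)\,u_b$.

Relative to the weight of $\cY$, the commutators with the cut-offs are $\lesssim(s/\mu_3)\min(1,\mu_2/s)\leq\mu_2/\mu_3$. By (A), freezing the coefficients costs $\mu_3/\ell$. Without the cut-offs, $K_0\pi_0$ would be the projection $\Pi$. Truncating the integral at $s=\mu_3$ costs $(\lambda/\mu_3)^{1/2}$. By \eqref{eq:mass}, the part of $K_0(\lambda^{-2}\pi_0h_2)$ in $s\geq\mu_3$ costs $(\lambda/\mu_3)^{3/2-\alpha}$.
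\end{proof}

The linear map $\mathcal Qf=h_1+h_2$ satisfies $\cD_0\mathcal Qf=\chi(R/6a)f+\mathcal Sf$ with $\|\mathcal S\|\lesssim a$. We set $\cP=\mathcal Q(1+\mathcal S)^{-1}$. The operators of the appendix are weakly continuous, hence so are $\mathcal Q$ and $\mathcal S$. The Neumann series converges in norm, so $\cP$ is weakly continuous too.
\end{proof}

\section{Quadratic estimates}\label{sec:quad}

For $0<T\leq a^2$ let $\mathfrak F$ be the set of $f\in\cY$ with $\|f\|_\cY\leq a^m$ that are supported in $\{a/8\leq\varsigma\leq a/4,\ t\geq-T\}$. Such a source will transmit the influence of the rest of the manifold.

\begin{lemma}\label{lem:h}
Let $a$ be small and $(\xi,f)\in\mathfrak X\times\mathfrak F$. Then there is $h=h(\xi,f)$ with $\|h\|_\cX\leq1$, weakly continuous in $(\xi,f)$, such that on $\{R\leq6a\}$
\begin{equation}\label{eq:heq}
\cD_\xi h+E_\xi+Q(h)=f.
\end{equation}
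Equivalently, $\Phi_\xi(G_\xi+h)=f+K_\xi(H\xi-\lambda^{-2}\pi_\xi h)$ there.
\end{lemma}

\begin{proof}
By the form of $Q$ we have $[Q(h)]_0\lesssim s^{-2}[h]_2^2$, with the corresponding bound for differences. So \eqref{eq:hsmall} gives $\|Q(h)-Q(h')\|_\cY\lesssim a\|h-h'\|_\cX$ on the unit ball. By lemma \ref{lem:approx} and theorem \ref{thm:linear}, the map
$$h\mapsto\cP\big(f-E_\xi-Q(h)-(\cD_\xi-\cD_0)h\big)$$
is a contraction of that ball, and its fixed point solves \eqref{eq:heq}. If $(\xi_j,f_j)$ converges weakly, then every weak limit of $h(\xi_j,f_j)$ is a fixed point for the limiting data. Uniqueness gives the continuity. The last formula follows from \eqref{eq:expand}.
\end{proof}

The bound $\|h\|_\cX\leq1$ only gives $|\lambda^{-2}\pi_\xi h|\pl\eps^{3/2}$. This is larger than $|\zeta^0|\pl\eps^2$, so it cannot serve as a right side for $H\xi$. The equation gains one more power of $\eps$.

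\begin{theorem}\label{thm:tangential}
The function $\gamma=\chi(\rho/2a)\lambda^{-2}\pi_\xi h(\xi,f)$ satisfies
$$|\gamma|_0\lesssim a\rho^{\tau-2},\qquad|\gamma|_1\lesssim a\rho^{\tau-2}\eps^{-1}.$$
\end{theorem}

\begin{proof}
Put $u=\pi_\xi h$.

\medskip
\textbf{Step 1.} For $\rho\leq5a$ we have $|Hu+\lambda^{-2}u|\pl\eps^{5/2}$.

\begin{proof}[Proof of step 1]
We apply $\pi_\xi$ to \eqref{eq:heq}. On the support of $K_\xi$ we may compute with $G[q]$. Let $h^v$ be the restriction of $h$ to the fibres and $L^v$ the Lichnerowicz Laplacian of the fibres. The second fundamental form of the fibres and $\Omega$ are $O(\ell^{-1})$. A vertical derivative of them costs $s^{-1}$ and one horizontal derivative costs $\ell^{-1}$. Hence
$$(\Lie_{D_t}h+L_Gh)^v=\Big(D_t-\sum_iD_iD_i+L^v\Big)h^v+O\big(\ell^{-1}s^{-1}[h]_2\big).$$
Fix a unit vector $v\in\R^3$ and put $K=K_\xi(v)$. Then $K$, $\ell D_iK$, $\ell^2D_iD_iK$ and $\ell^2D_tK$ are $O(\lambda^{-2}w^{-4})$. The same holds for $\ell^2L^vK$, because $L^vk_q(v)=0$ and the cut-off varies at the scale $\ell$. We differentiate $\int\langle h^v,K\rangle$ under the integral and integrate $L^v$ by parts. This gives
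$$\big|\pi_\xi(\Lie_{D_t}h+L_Gh)-Hu\big|\lesssim\int_{\text{fibre}}\frac{\rho^ms^{-3/2}}{\ell\,\lambda^2w^4}\lesssim\ell^{-1}\rho^m\lambda^{1/2}\pl\eps^{5/2}.$$
Next, $\pi_\xi K_\xi=1+O(\lambda^4\ell^{-4})$, so $\pi_\xi K_\xi(\lambda^{-2}u)$ equals $\lambda^{-2}u$ up to $\pl\eps^{11/2}$. We have $|\pi_\xi E_\xi|\pl\eps^4$ by lemma \ref{lem:approx}, and $|\pi_\xi Q(h)|\lesssim\rho^{2m}\lambda^{-1}\pl\eps^3$. Finally $\pi_\xi f\neq0$ only where $\rho\gtrsim a$, and there $|\pi_\xi f|\lesssim a^m\rho^m\lambda^{-1/2}\pl\eps^{7/2}$.
\end{proof}

\textbf{Step 2.} We prove the theorem.

\begin{proof}[Proof of step 2]
Let $b=(x_b,t_b)$ satisfy $\rho(b)\leq\frac92a$. On the backward parabolic ball of radius $c\ell$ around $b$, the scale $\lambda$ is comparable with $\lambda(b)$. For a suitable constant $C$ the function $|x-x_b|^2+(t_b-t)+C\lambda(b)^2$ is a supersolution of $H+\lambda^{-2}$ there. The maximum principle gives
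$$|u(b)|\lesssim\lambda^2\sup|Hu+\lambda^{-2}u|+\lambda^2\ell^{-2}\sup|u|\pl\lambda^2\eps^{5/2}.$$
By step 1 and the interior $L^p$ estimates, the $C^{1,\alpha}$-norm of $\lambda^{-2}u$ at the scale $\lambda$ is $\pl\eps^{5/2}$. Passing to the scale $\rho$, we find $|\gamma|_0\pl\eps^{5/2-\alpha}$ and $|\gamma|_1\pl\eps^{3/2-\alpha}$. Since $\frac52-\alpha=\frac94+\frac18$, the theorem follows from \eqref{eq:gain}.
\end{proof}
\end{proof}

\section{The flow on a closed manifold}\label{sec:fix}

The field $\cT_0$ preserves $x$ and $|y|$, and therefore $\varsigma$. Its flow identifies $\{\varsigma\leq3a,\ -a^2\leq t<0\}$ with $U\times[-a^2,0)$, where $U$ is a compact domain in $X\times\R^{n-4}$. In this identification $\cT_0=\partial_t$. Away from $\varsigma=0$ the metric $G_0$ extends smoothly to $t=0$.

Since $n\geq5$ and $T^*S^2\oplus\R$ is trivial, $X\times\R^{n-4}$ is diffeomorphic to $S^2\times\R^{n-2}$, which is an open subset of $\R^n$. Thus $U$ embeds in any given closed $n$-manifold $M$. We fix such an embedding and a smooth metric $\bar g$ on $M$, and we extend $\varsigma$ so that $\varsigma>3a$ outside $U$.

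\begin{theorem}[Existence]\label{thm:exist}
For $a$ small and then $T$ small, there are $g,G,\cT$ on $M\times[-T,0)$ which satisfy the hypotheses of lemma \ref{lem:gauge} and have the following properties.
\begin{enumerate}
\item On $\{\varsigma\leq a/8\}$ we have $(g,G,\cT)=(G_\xi+h,G_\xi,\cT_\xi)$, with $\xi\in\mathfrak X$ and $\|h\|_\cX\leq1$.
\item On $\{\varsigma\geq a/16\}$ the metric $g$ is uniformly equivalent to $\bar g$ and bounded in $C^{2,\alpha}$ up to $t=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We define a map $(\xi,f)\mapsto(\xi',f')$ of $\mathfrak X\times\mathfrak F$ to itself. Let $h=h(\xi,f)$, and let $\gamma$ be as in theorem \ref{thm:tangential}.

\medskip
\textbf{Step 1.} There is $\xi'\in\mathfrak X$, weakly continuous in $(\xi,f)$, with $H\xi'=\gamma$.

\begin{proof}[Proof of step 1]
Lemma \ref{lem:flat} gives a solution with $|\xi'|\lesssim a\rho^\tau$. The Schauder estimates at the scale $\rho$ and theorem \ref{thm:tangential} give $|\xi'|_2\lesssim a\rho^\tau$ and $|\xi'|_3\lesssim a\rho^\tau\eps^{-1}$. So $\xi'\in\mathfrak X$ if $a$ is small.
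\end{proof}

From now on $a$ is fixed. We write $C_a$ for constants which may depend on $a$, $M$ and $\bar g$, but not on $T$, $\xi$ or $f$. With $\chi_1=\chi(\varsigma/a)$ we define, on $M\times[-T,0)$,
$$G=\chi_1G_\xi+(1-\chi_1)\bar g,\qquad\cT=\partial_t+\chi_1(\cT_\xi-\cT_0),\qquad\tilde g=G+\chi_1h.$$
Let $\Phi$ be the operator with the data $G,\cT$. It agrees with $\Phi_\xi$ for $\varsigma\leq a$. On $M'=\{\varsigma\geq a/16\}$ the metrics $G$ and $\tilde g$ are uniformly positive and bounded by $C_a$ in $C^{2,\alpha}$, and $\cT$ is bounded by $C_a$ in $C^{1,\alpha}$. Consider the outer problem
\begin{equation}\label{eq:outer}
\Phi(\tilde g+u)=\chi(2\varsigma/a)\,\Phi(\tilde g)\ \text{ on }M'\times[-T,0),\qquad u|_{t=-T}=0,\quad u|_{\partial M'}=0.
\end{equation}
The compatibility condition holds, because $u=0$ solves the equation near $\partial M'$. By the short time theory for quasilinear parabolic equations, for $T\leq C_a^{-1}$ there is a unique solution, and $\|u\|_{C^{2,\alpha}}\leq C_a$. In particular $|u|\leq C_aT$. We put $\chi_2=1-\chi(8\varsigma/a)$ and
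$$g=\tilde g+\chi_2u.$$
We define $f'=\Phi(\tilde g)-\Phi(g)$ on $\{\varsigma\leq a/2,\ t\geq-T\}$, and $f'=0$ elsewhere.

\medskip
\textbf{Step 2.} If $T$ is small, then $f'\in\mathfrak F$, and $f'$ is weakly continuous in $(\xi,f)$.

\begin{proof}[Proof of step 2]
For $\varsigma\leq a/8$ we have $g=\tilde g$, and for $a/4\leq\varsigma\leq a/2$ we have $\Phi(g)=\Phi(\tilde g)$ by \eqref{eq:outer}. So $f'$ has the required support. On $\{a/16\leq\varsigma\leq a/2\}$ the equation \eqref{eq:outer} is a homogeneous linear parabolic equation for $u$, with coefficients bounded by $C_a$ in $C^{0,\alpha}$ and with zero initial values. The local Schauder estimate up to the initial time bounds $u$ by $C_a\sup|u|\leq C_aT$ in $C^{2,\alpha}$ near $\{a/8\leq\varsigma\leq a/4\}$. Moreover $\partial_tu=0$ there at $t=-T$. Hence $f'$ vanishes at $t=-T$, and $\|f'\|_\cY\leq C_aT\leq a^m$ for $T$ small. The continuity follows from the uniform bounds and the uniqueness of $u$.
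\end{proof}

\textbf{Step 3.} We prove the theorem.

\begin{proof}[Proof of step 3]
The set $\mathfrak X\times\mathfrak F$ is convex, and it is compact for locally uniform convergence. By the Schauder-Tychonoff theorem our map has a fixed point. At this point $H\xi=\lambda^{-2}\pi_\xi h$ for $\rho\leq2a$. So lemma \ref{lem:h} gives $\Phi(\tilde g)=f$ on $\{\varsigma\leq a\}$. For $\varsigma\leq a/2$ we get $\Phi(g)=f-f'=0$. For $\varsigma\geq a/2$ we get $\Phi(g)=\chi(2\varsigma/a)f=0$ from \eqref{eq:outer}. Properties (1) and (2) hold by construction.
\end{proof}
\end{proof}

\section{A priori estimate for the scalar curvature}\label{sec:scal}

The bound on $h$ does not control the scalar curvature directly, since $\nabla^2h$ may be as large as $\eps^{-1/2}$. We use the evolution equation instead.

\begin{theorem}\label{thm:scal}
The metric $g$ of theorem \ref{thm:exist} has bounded scalar curvature on $M\times[-T/2,0)$.
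\end{theorem}

\begin{proof}
The lower bound follows from \eqref{eq:scal} and the maximum principle. For $\varsigma\geq a/8$ the whole curvature tensor is bounded. On $\{\varsigma\leq a/8\}$, lemma \ref{lem:approx} and $\|h\|_\cX\leq1$ give
$$|\Ric(g)|^2\lesssim R^{2m}s^{-5}.$$
Let $\square=\cT-W-\Delta_g$, let $B=\chi(s/\ell)w^{-1}$, and let $c_1>0$ be a small constant.

Suppose first that $s\leq c_1\ell$. By (A), lemma \ref{lem:approx} and \eqref{eq:hsmall}, the operator $\square$ differs from the heat operator of the frozen metric by a relative error $O(c_1+a)$ at the scale $s$. Hence \eqref{eq:barrier} with $\beta=1$ gives $\square B\geq\frac12\lambda^{-2}w^{-3}$, if $c_1$ and $a$ are small. In the same region
$$|\Ric(g)|^2\lesssim\rho^{2m}\lambda^{-3}\cdot\lambda^{-2}w^{-3},\qquad\rho^{2m}\lambda^{-3}\pl\eps.$$
Thus $|\Ric(g)|^2\lesssim\square B$ there.

Suppose now that $s\geq c_1\ell$. Then $s\gtrsim R^3$, so $|\Ric(g)|$ is bounded. Moreover $|\square B|\lesssim\lambda\ell^{-3}$ is bounded.

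Therefore $\square(\Scal(g)-CB-C't)\leq0$ on $\{\varsigma\leq a/8\}$ for suitable constants $C$ and $C'$. The scalar curvature is bounded at $t=-T/2$ and on $\{\varsigma=a/8\}$, and $0\leq B\leq1$. The maximum principle gives the upper bound.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Lemma \ref{lem:gauge} turns the solution of theorem \ref{thm:exist} into a smooth Ricci flow on $M\times[-T/2,0)$, and its scalar curvature is bounded by theorem \ref{thm:scal}. It remains to determine the rate at which the curvature blows up.

On $\{\varsigma\leq a/8\}$ the metric $g$ has bounded geometry at the scale $s$. Since $m+2=2N$,
$$|\Rm(g)|\lesssim s^{-2}\leq\lambda^{-2}\lesssim\rho^{-2N}\leq|t|^{-N}.$$
Outside this set the curvature is bounded.

For the lower bound choose $x_*$ with $P_m(x_*,-1)=0$, and put $x_t=|t|^{1/2}x_*$. At $(x_t,t)$ we have
$$\lambda^2=|P_{m+2}(x_*,-1)|\,|t|^N,\qquad P_{m+2}(x_*,-1)\neq0.$$
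Take as base point a point of the zero section over $x_t$. On any ball of radius $O(\lambda)$ around it, $g$ differs from the frozen metric $\lambda^2g_1+|dx|^2$ by a relative amount $\pl\eps^{1/4}$ in $C^2$. This follows from (A), \eqref{eq:diff} and $[h]_2\pl\eps^{3/2}$. Hence $\lambda^{-2}g(t)$ converges to $g_1+|dx|^2$ in the pointed $C^2$ sense as $t\to0$. In particular $\max_M|\Rm|\geq c|t|^{-N}$ for $t$ close to $0$. We restrict the flow to such times and translate the time variable. This proves theorem \ref{thm:main}.\qed

\appendix
\section{Estimates on the model spaces}

\begin{lemma}\label{lem:flat}
There is a weakly continuous linear right inverse $f\mapsto u$ of the flat heat operator on $\R^4\times\R^{n-4}\times(-\infty,0)$ with the following property. If $f$ is supported in $R\leq1$ and $|f|\leq R^m|y|^{-5/2}$, then $|u|\lesssim R^m|y|^{-1/2}$ for $R\leq1$. Likewise, on $\R^{n-4}\times(-\infty,0)$ there is a right inverse of $H$ such that $|f|\leq\rho^{\tau-2}$ implies $|u|\lesssim\rho^\tau$ for $\rho\leq1$.
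\end{lemma}

\begin{proof}
Write $f=\sum_\delta f_\delta$, where $\delta$ runs over the dyadic numbers and $f_\delta$ is supported in $\delta/2\leq R\leq2\delta$. Let $u_\delta$ be the heat potential of $f_\delta$. Integrating the heat kernel over $x$ and $t$ gives the Green function of $\R^4$, and $-\Delta|y|^{-1/2}=\frac34|y|^{-5/2}$. Therefore $|u_\delta|\lesssim\delta^m|y|^{-1/2}$.

The function $u_\delta$ is caloric for $R<\delta/2$. Hence its derivatives of parabolic order $j$ are $\lesssim\delta^{m-1/2-j}$ for $R\leq\delta/4$. Let $p_\delta$ be its Taylor polynomial at the origin of parabolic degree $m-1$, which is caloric. Then
\begin{align*}
|u_\delta-p_\delta|&\lesssim\delta^{-1/2}R^m&&\text{for }R\leq\delta/4,\\
|u_\delta-p_\delta|&\lesssim\delta^m|y|^{-1/2}+\delta^{1/2}R^{m-1}&&\text{for }R\geq\delta/4.
\end{align*}
Summing the geometric series, we see that $u=\sum_\delta(u_\delta-p_\delta)$ has the required bound. Weak continuity follows by dominated convergence. In the second case $|u_\delta|\lesssim\delta^\tau$, and we subtract the Taylor polynomial of degree $\lfloor\tau\rfloor$. The series converge because $\tau\notin\mathbb Z$.
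\end{proof}

On $X\times\R^{n-4}$ with the metric $g_1+|dx|^2$ we have $L=L^X-\Delta_x$. Here $L^X$ acts as the Lichnerowicz Laplacian of $X$ on the vertical components and as $\nabla^*\nabla$ on the others. For the latter there is no decaying kernel, so the last two assertions of lemma \ref{lem:kernel} hold for $L^X$. Let $\Pi$ be the fibrewise $L^2$-projection to $\mathcal K$. It is defined on tensors of order $O(w^{-\beta})$ for every $\beta>0$. The norms $[\,\cdot\,]_j$ are now taken at the scale $w$.

\begin{lemma}\label{lem:model}
Let $\beta\in\{\frac12,\frac32\}$. Let $f$ be defined for $t<0$, vanish for $t\leq t_0$, and satisfy $[f]_0\leq w^{-\beta-2}$. Then the solution of
$$(\partial_t+L+\Pi)u=f,\qquad u=0\ \text{ for }t\leq t_0,$$
satisfies $[u]_2\leq Cw^{-\beta}$, with $C$ independent of $t_0$. For fixed $t_0$ it depends weakly continuously on $f$.
\end{lemma}

\begin{proof}
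The heat flow of $L$ preserves the space of tensors with $\sup w^\beta|u|<\infty$ on finite time intervals, and $\Pi$ is bounded on this space. So there is a unique solution with $A=\sup w^\beta|u|<\infty$. Once the estimate is proved, weak continuity follows from uniqueness.

\medskip
\textbf{Step 1.} A solution of $(\partial_t+L+\Pi)u=0$ on $t\leq0$ with $|u|\leq w^{-\beta}$ vanishes.

\begin{proof}[Proof of step 1]
For $\kappa\in\mathcal K$ the bounded function $\int_X\langle u,\kappa\rangle$ is annihilated by $H+1$, so it is zero. Hence $\Pi u=0$. Let $u'$ be $\partial_tu$ or $\Delta_xu$. It solves the same equation, and the interior estimates at the scale $w$ give $u'=O(w^{-\beta-2})$ with derivatives. Thus $\varphi=\int_X|u'|^2$ is bounded, and
$$H\varphi=-2\int_X|\nabla_xu'|^2-2\int_X\langle L^Xu',u'\rangle\leq0.$$
Suppose that $\sup\varphi>0$. After passing to a limit of translates in $(x,t)$, we may assume that the supremum is attained at $(0,0)$. The strong maximum principle then shows that $\varphi$ is constant. So $u'(\cdot,x,t)\in\mathcal K$ by lemma \ref{lem:kernel}, which contradicts $\Pi u'=0$. Therefore $\partial_tu=\Delta_xu=0$ and $L^Xu=0$. Lemma \ref{lem:kernel} gives $u=\Pi u=0$.
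\end{proof}

\textbf{Step 2.} We prove the estimate.

\begin{proof}[Proof of step 2]
Since $|\Rm|=O(w^{-6})$ and $|\Pi u|\leq CAw^{-4}$, Kato's inequality gives
$$(\partial_t-\Delta)|u|\leq w^{-\beta-2}+CAw^{-4}.$$
Comparison with the barriers \eqref{eq:barrier} for the exponents $\beta$ and $\frac74$ yields
$$w^\beta|u|\leq C+CAw^{\beta-7/4}.$$
Suppose that $A\to\infty$ along a sequence of solutions. Then the points where $w^\beta|u|\geq A/2$ have bounded $w$. We translate such a point to $(x,t)=(0,0)$ and divide by $A$. The local estimates and dominated convergence produce a nonzero limit as in step 1, which is impossible. Hence $A\leq C$.

The functions $\int_X\langle u,\kappa\rangle$ are now bounded, and so are their images under $H+1$. They are thus bounded in $C^{0,\alpha}$ at the unit scale. Consequently $[\Pi u]_0\leq Cw^{-4+\alpha}\leq Cw^{-\beta-2}$, and the Schauder estimates at the scale $w$ finish the proof.
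\end{proof}
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bam} R. H. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. \textbf{188} (2018).

\bibitem{BZ} R. H. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. \textbf{319} (2017).

\bibitem{Bes} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Biq} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. \textbf{192} (2013).

\bibitem{BK} S. Brendle and N. Kapouleas, \emph{Gluing Eguchi-Hanson metrics and a question of Page}, Comm. Pure Appl. Math. \textbf{70} (2017).

\bibitem{BD} R. Buzano and G. Di Matteo, \emph{A local singularity analysis for the Ricci flow and its applications to Ricci flows with bounded scalar curvature}, Calc. Var. Partial Differential Equations \textbf{61} (2022).

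\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. \textbf{219} (2020).

\bibitem{DO} A. Deruelle and T. Ozuch, \emph{Orbifold singularity formation along ancient and immortal Ricci flows}, preprint, 2024.

\bibitem{EMT} J. Enders, R. M\"uller and P. M. Topping, \emph{On type-I singularities in Ricci flow}, Comm. Anal. Geom. \textbf{19} (2011).

\bibitem{Ham} R. S. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995.

\bibitem{HHM} T. Hausel, E. Hunsicker and R. Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. \textbf{122} (2004).

\bibitem{Hong} Y.-J. Hong, \emph{Harmonic maps into the moduli spaces of flat connections}, Ann. Global Anal. Geom. \textbf{17} (1999).

\bibitem{Jan} R. Janner, \emph{Perturbed geodesics on the moduli space of flat connections and Yang-Mills theory}, arXiv preprint, June 2010.

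\bibitem{JK} D. Joyce and S. Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi-Hanson spaces}, J. Differential Geom. \textbf{117} (2021).

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and quasi-linear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{Ohigh} OpenAI, \emph{A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup}, preprint, September 2026, github.com/openai/math.

\bibitem{O4} OpenAI, \emph{Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint, September 2026, github.com/openai/math.

\bibitem{Ses} N. \v Se\v sum, \emph{Curvature tensor under the Ricci flow}, Amer. J. Math. \textbf{127} (2005).

\bibitem{Sim} M. Simon, \emph{Extending four dimensional Ricci flows with bounded scalar curvature}, Comm. Anal. Geom. \textbf{28} (2020).

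\bibitem{Sto} M. Stolarski, \emph{Existence of mean curvature flow singularities with bounded mean curvature}, Duke Math. J. \textbf{172} (2023).

\bibitem{Sze} G. Sz\'ekelyhidi, \emph{Degenerations of $\mathbb C^n$ and Calabi-Yau metrics}, Duke Math. J. \textbf{168} (2019).

\bibitem{Vel} J. J. L. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{21} (1994).

\bibitem{Zha} Z. Zhang, \emph{Scalar curvature behavior for finite-time singularity of K\"ahler-Ricci flow}, Michigan Math. J. \textbf{59} (2010).

\end{thebibliography}
\end{document}
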